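\documentclass[12pt]{amsart}
\usepackage[letterpaper,margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Bi-Lipschitz unknotting]{Bi-Lipschitz unknotting and ambient parameterizations in co-dimension at least three}
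\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A bi-Lipschitz parameterization of an $n$-dimensional set in $\R^{n+d}$ can mean a map defined on $\R^n$, or a homeomorphism of the whole space that carries an $n$-plane onto the set. Maps of the second kind usually come from Reifenberg's construction, which needs the set to be nearly flat. We prove that the two notions coincide when $d\geq3$: every $L$-bi-Lipschitz embedding of $\R^n$ into $\R^{n+d}$ extends to a $K$-bi-Lipschitz homeomorphism of $\R^{n+d}$, where $K$ depends only on $n$, $d$ and $L$. No flatness or smallness is assumed. This is the Lipschitz counterpart of Zeeman's unknotting theorem. We also show that every Lipschitz submanifold of co-dimension at least three is locally bi-Lipschitz flat. The restriction on the co-dimension is sharp.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

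\section{Introduction}\label{Intro}

A bi-Lipschitz parameterization lets one do analysis on a rough set $M\subset\R^{n+d}$ as if it were a plane. There are two versions of this notion. An \emph{intrinsic} parameterization is a bi-Lipschitz map of $\R^n$ onto $M$. It transfers to $M$ such properties as Ahlfors regularity and Poincar\'e inequalities. An \emph{ambient} parameterization is a bi-Lipschitz homeomorphism of $\R^{n+d}$ that takes an $n$-plane onto $M$. It also straightens the complement of $M$, at all locations and scales at once.

The main source of ambient parameterizations is the construction of Reifenberg \cite{Re}. Toro \cite{To} and David and Toro \cite{DT} found square summability conditions under which this construction gives bi-Lipschitz maps. Merhej derived such conditions from a Poincar\'e inequality and a bound on the oscillation of the tangent planes, first for hypersurfaces \cite{M1} and then in every co-dimension.

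\begin{theorem}[see \cite{M2}, Theorem 1.2]\label{merhej}
Let $M\subset B_2(0)\subset\R^{n+d}$ be an $n$-Ahlfors regular rectifiable set with $0\in M$, and let $\mu$ be $n$-dimensional Hausdorff measure on $M$. Suppose that $M$ supports a $(1,2)$-Poincar\'e inequality for the tangential gradient. Write $\pi_y$ for the orthogonal projection onto $T_yM$, and $A_{x,r}$ for its $\mu$-average over $B_r(x)$. There are $\epsilon_0,\theta_0>0$, depending only on the dimensions and on the constants in these hypotheses, such that if
\[
\int_0^1\frac1{\mu(B_r(x))}\int_{B_r(x)}|\pi_y-A_{x,r}|^2\,d\mu(y)\,\frac{dr}r<\epsilon_0^2\qquad\text{for }x\in M\cap B_1(0),
\]
then $M\cap B_{\theta_0}(0)$ lies in the image of an $n$-plane under a bi-Lipschitz homeomorphism of $\R^{n+d}$.
\end{theorem}

Other methods, such as those of Bonk and Lang \cite{BL} and of Bi and Zhou \cite{BZ} for surfaces, give intrinsic parameterizations. Moreover, a general bi-Lipschitz image of $\R^n$ satisfies no small flatness condition. One is led to ask what, apart from the metric of $M$, is needed for an ambient parameterization. In terms of maps: when does a bi-Lipschitz embedding $f:\R^n\to\R^{n+d}$ extend to a bi-Lipschitz homeomorphism of $\R^{n+d}$?

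Tukia \cite{Tu} showed that it always does when $n=d=1$. In the other cases with $d\le2$ there are knotted or wild examples. For $d\geq3$, topology suggests a positive answer. Zeeman \cite{Ze} proved that piecewise linear spheres of co-dimension at least three are unknotted, and Stallings \cite{St} proved a topological version for locally flat spheres. Gauld and V\"ais\"al\"a \cite{GV} obtained Lipschitz flattening theorems under the hypothesis of local Lipschitz flatness; see \cite{LV} for the foundations of this subject.

Without that hypothesis, extensions were known under additional assumptions. They exist if the bi-Lipschitz constant is close to $1$ \cite{TV2}, for suitable almost affine maps \cite{ABT}, if a quasiconformal extension is given and $n+d\neq4$ \cite{TV3}, and for semialgebraic maps when $d\ge n+2$ \cite{BFJ}. One can also extend after adding $n$ dimensions to the ambient space, by a trick of Klee \cite{Kl}. To our knowledge the general question has remained open, even for curves in $\R^4$. We settle it here. We identify $\R^n$ with $\R^n\times\{0\}\subset\R^{n+d}$.

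\begin{theorem}\label{main}
Let $n\geq1$, $d\geq3$ and $L\geq1$. There exists $K=K(n,d,L)$ such that every $L$-bi-Lipschitz map $f:\R^n\to\R^{n+d}$ extends to a $K$-bi-Lipschitz homeomorphism $G:\R^{n+d}\to\R^{n+d}$.
\end{theorem}

Thus in co-dimension at least three the ambient parameterization problem depends only on the metric of $M$. For large $d$ this is also true for sets with holes, which are the sets that occur in Theorem \ref{merhej}.

\begin{corollary}\label{cor}
Let $d\geq3$.
\begin{enumerate}[(i)]
\item A set $M\subset\R^{n+d}$ has an ambient bi-Lipschitz parameterization if and only if it is bi-Lipschitz equivalent to $\R^n$.
\item Every $L$-bi-Lipschitz embedding $S^n\to S^{n+d}$ extends to a bi-Lipschitz homeomorphism of $S^{n+d}$, with constant depending only on $n$, $d$ and $L$.
\item If also $d\geq n+1$, then a compact set $M\subset\R^{n+d}$ lies in the image of an $n$-plane under a bi-Lipschitz homeomorphism of $\R^{n+d}$ if and only if $M$ admits a bi-Lipschitz embedding into $\R^n$.
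\end{enumerate}
\end{corollary}

We also prove a local version. A set $M\subset\R^{n+d}$ is an $n$-dimensional \emph{Lipschitz submanifold} if each of its points has a relative neighborhood that is bi-Lipschitz equivalent to an open subset of $\R^n$.

\begin{theorem}\label{local}
Let $M\subset\R^{n+d}$ be an $n$-dimensional Lipschitz submanifold, with $d\geq3$. For every $p\in M$ there are a ball $B$ centered at $p$ and a bi-Lipschitz homeomorphism $G$ of $\R^{n+d}$ such that $M\cap B=G(\R^n)\cap B$.
\end{theorem}

Together with Tukia's theorem and classical examples, Theorem \ref{main} decides the extension question for every pair of dimensions.

\begin{proposition}\label{sharp}
Let $n,d\geq1$. Every bi-Lipschitz embedding $\R^n\to\R^{n+d}$ extends to a bi-Lipschitz homeomorphism of $\R^{n+d}$ if and only if $d\geq3$ or $n=d=1$.
\end{proposition}

The proof of Theorem \ref{main} begins as Reifenberg's does. We approximate $f$ at each scale, and move each approximation onto the next by a homeomorphism of space. Our approximations are piecewise linear, and they come from qualitative theorems of geometric topology. We make them uniform by drawing all local pieces from finite lists. This device is due to Carleson \cite{Ca} and to Tukia and V\"ais\"al\"a \cite{TV1}. It relies on compactness, so we obtain no explicit value for $K$.

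Two difficulties remain. First, the infinite composition of the homeomorphisms could collapse part of the complement onto $f(\R^n)$. We prevent this by making each of them repel points from the approximating surface. Second, the twisting of the normal directions could accumulate from scale to scale. To control it, we assemble all the approximations into one copy of the hyperbolic space $\Hy^{n+1}$ and trivialize its normal block bundle. The obstructions to doing so with finitely many local pieces are bounded cocycles of degree at least two. On hyperbolic space such cocycles have bounded primitives, a fact used by Gromov \cite{Gr}. Obstructions in bounded cochains were applied to manifolds of bounded geometry by Attie, Block and Weinberger \cite{ABW}.

Section \ref{Pre} contains definitions and the results we quote. In Section \ref{secPL} we construct the approximations and the maps between them. In Section \ref{secMT} we prove Theorem \ref{main} and Corollary \ref{cor}. Theorem \ref{local} is proved in Section \ref{secloc}, and Proposition \ref{sharp} in Section \ref{secopt}.

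\section{Preliminaries}\label{Pre}

We put $N=n+d$, and assume $d\ge3$ until Section \ref{secopt}. Points of $\R^N$ are sometimes written $(x,z)\in\R^n\times\R^d$. We write $I^m=[-1,1]^m$, $|z|_\infty=\max_i|z_i|$, and $\|\cdot\|$ for the supremum norm of a map. A map $f$ is \emph{$L$-bi-Lipschitz} if $L^{-1}|x-x'|\le|f(x)-f(x')|\le L|x-x'|$ for all $x,x'$. Unless stated otherwise, $c$ and $C$ are positive constants that depend only on $n$, $d$ and $L$.

We abbreviate piecewise linear to PL. Triangulations are locally finite. A PL embedding of a compact polyhedron is bi-Lipschitz. If two compact polyhedra $P,P'$ meet, then $\dist(y,P')$ is comparable to $\dist(y,P\cap P')$ for $y\in P$, with constants depending on $P$ and $P'$.

We start with three theorems from geometric topology.

\begin{theorem}[Zeeman \cite{Ze}]\label{zeeman}
Every proper pair of PL balls of co-dimension at least three is PL homeomorphic to a standard pair. Consequently, let $j:I^n\to I^N$ be a PL embedding that is the inclusion on $\partial I^n$ and maps the interior into the interior. Then $j$ extends to a PL homeomorphism of $I^N$ that is the identity on $\partial I^N$.
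\end{theorem}

For the second statement, take a PL homeomorphism $h$ of $I^N$ such that $h\circ j$ is the inclusion. The cone $\hat h$ on $h|_{\partial I^N}$ fixes $I^n$ pointwise, and $h^{-1}\circ\hat h$ is the extension.

\begin{theorem}[see \cite{Mi} for (a), \cite{Ed} for (b), and \cite{DV}, Chapter 5]\label{close}
\leavevmode
\begin{enumerate}[(a)]
\item Every topological embedding of an $n$-cube into $\R^N$ is a uniform limit of PL embeddings.
\item Let $h:P\to\R^N$ be a topological embedding of a compact polyhedron of dimension at most $N-3$. For each $\epsilon>0$ there is $\delta>0$ with the following property. If $g_0,g_1:P\to\R^N$ are PL embeddings within $\delta$ of $h$, then there is a PL homeomorphism $\psi$ of $\R^N$ with $\psi\circ g_0=g_1$ and $\|\psi-\id\|<\epsilon$.
\end{enumerate}
\end{theorem}

\begin{definition}
A closed set $Z\subset\R^N$ is \emph{$1$-LCC} if every neighborhood $U$ of a point of $Z$ contains a neighborhood $V$ of that point such that all loops in $V\setminus Z$ are contractible in $U\setminus Z$.
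\end{definition}

\begin{theorem}[see \cite{BS} and \cite{DV}, Chapter 5, for (a), and \cite{Co,Bi2} for (b)]\label{tame}
Let $N\geq5$.
\begin{enumerate}[(a)]
\item An embedding of a cube of $\R^n$ into $\R^N$ with $1$-LCC image extends to a homeomorphism of $\R^N$ that is the identity outside a compact set.
\item Such a homeomorphism is a locally uniform limit of PL homeomorphisms of $\R^N$.
\end{enumerate}
\end{theorem}

Part (a) combines the taming theorem, which makes the embedding PL by a compactly supported homeomorphism, with the flatness of PL cells of co-dimension at least three.

Next we recall the normal block bundle of Rourke and Sanderson \cite{RS1,RS2}. Let $\cJ$ triangulate an oriented PL manifold without boundary. Let $\cM$ be a full subcomplex that is an oriented PL submanifold of co-dimension $d$, also without boundary. Let $\varphi:\cJ\to[0,1]$ be affine on simplices, equal to $0$ at the vertices of $\cM$ and to $1$ at the others. A simplex is \emph{mixed} if $\varphi$ is not constant on it. It is then a join $\alpha*\beta$ with $\varphi=0$ on $\alpha$ and $\varphi=1$ on $\beta$. Form the derived subdivision $\cJ'$, starring each mixed simplex at the midpoint of the barycenters of $\alpha$ and $\beta$, and the other simplices at their barycenters.

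The cells dual in $\cM$ to the simplices of $\cM$ form a cell complex $\cX$. If $e$ is dual to $\sigma$ in $\cM$, the \emph{block over $e$} is the cell dual to $\sigma$ in $\cJ$. These ball pairs are unknotted by Theorem \ref{zeeman}, and they form a block bundle over $\cX$. Its total space and the boundary of the total space are
\[
\cN=\{\varphi\le1/2\},\qquad\partial\cN=\{\varphi=1/2\}.
\]
A \emph{trivialization} over a subcomplex $\cX_0$ is a PL homeomorphism $\tau$ from $\cX_0\times I^d$ to the union of the blocks over $\cX_0$, such that $\tau(p,0)=p$ and $\tau(e\times I^d)$ is the block over $e$. We use only trivializations that respect the orientations. Let $\Gamma_i=\pi_i(\widetilde{PL}_d)$, $i\geq1$, be the homotopy groups of the structure group. They are abelian, and the usual obstruction theory reads as follows.

\begin{enumerate}[(O1)]
\item There are trivializations over the vertices, and they extend over each edge.
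\item For $j\geq2$, a trivialization $\tau$ over the $(j-1)$-skeleton has an obstruction cocycle $o(\tau)\in C^j(\cX;\Gamma_{j-1})$. Its value on an oriented cell $e$ depends only on the oriented block bundle over $e$ and on the restriction of $\tau$ over $\partial e$. This value is zero exactly when $\tau$ extends over $e$.
\item If $e$ is an oriented $(j-1)$-cell, each element of $\Gamma_{j-1}$ is represented by a PL homeomorphism of $e\times I^d$ that is the identity on $(\partial e\times I^d)\cup(e\times\{0\})$. Composing $\tau$ over each such $e$ with a representative of $a(e)$ changes $o(\tau)$ by the coboundary $\partial^*a$.
\end{enumerate}

Finally, we define the finiteness property that provides all our estimates.

\begin{definition}
A family of PL maps $\R^p\to\R^q$ has \emph{finite type} if, up to adding constants in $\Z^q$, only finitely many maps occur among
\[
[0,1]^p\ni x\mapsto g(v+x),\qquad g\text{ in the family},\quad v\in\Z^p.
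\]
\end{definition}

The same finiteness then holds with any bounded cube in place of $[0,1]^p$, and the family is uniformly Lipschitz. Hence the compositions of two families of finite type form a family of finite type. The dilations by an integer and by its reciprocal have finite type. If a family of finite type consists of homeomorphisms with $\|g-\id\|$ uniformly bounded, then the inverses have finite type, since $g^{-1}$ on a unit cube is determined by $g$ on a concentric cube of fixed size.

We call a triangulation of $\R^p$ \emph{periodic} if it is invariant under $\Z^p$. Given finitely many simplices, there is a periodic triangulation in which all their integer translates are subcomplexes; one triangulates the torus compatibly with their images. So the members of a family of finite type are affine on the simplices of a single periodic triangulation, and the images of these simplices fall into finitely many classes modulo $\Z^q$.

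We shall often choose an object near each cube of a grid, subject to conditions that involve only finitely many possible data up to integer translations. We then choose one object for each possibility and use its translates. We refer to this as \emph{making finite choices}.

\section{Piecewise linear approximations of $f$}\label{secPL}

The goal of this section is Theorem \ref{steps}, which gives the maps from one scale to the next. We begin with a purely topological statement.

\begin{lemma}\label{flat}
Let $D\subset\R^n$ be a closed cube and let $f:D\to\R^N$ be bi-Lipschitz. Then $f$ extends to a homeomorphism $H$ of $\R^N$ that is at bounded distance from a linear isometry and is a locally uniform limit of PL homeomorphisms.
\end{lemma}

\begin{proof}
Suppose $N\geq5$. Let $B$ be an open ball, and span a polygonal loop in $B\setminus f(D)$ by a PL disk $u:I^2\to B$. The vectors $v$ for which $u(I^2)+v$ meets $f(D)$ form a Lipschitz image of $D\times I^2$. This is a null set, because $n+2<N$. So an arbitrarily small translate of the disk avoids $f(D)$, and the loop is contractible in $B\setminus f(D)$. Thus $f(D)$ is $1$-LCC, and Theorem \ref{tame} applies.

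The remaining case is $n=1$, $N=4$, where we use Klee's trick. The directions of the chords of $f$ form a locally Lipschitz image of a planar set, hence a null subset of $S^3$. After a rotation, the first coordinate direction is not among them. Then $f=(f_1,f_2)$ with $f_2:D\to\R^3$ injective. Extend $f_2$ to a bounded continuous map on $\R$. Choose a bounded continuous $\phi:\R^3\to\R$ with $\phi(f_2(x))=f_1(x)-x$ for $x\in D$. Put
\[
H(x,z)=\big(x+\phi(z+f_2(x)),\ z+f_2(x)\big).
\]
This is a composition of two shears, and it extends $f$. Replacing $\phi$ and $f_2$ by PL approximations gives the required PL homeomorphisms.
\end{proof}

\begin{lemma}\label{extend}
Let $Y\subset X$ be compact polyhedra in a closed cube $D\subset\R^n$, and let $\cF$ be a compact set of embeddings $D\to\R^N$. For each $\epsilon>0$ there is $\delta>0$ with the following property. If $h\in\cF$ and $g:Y\to\R^N$ is a PL embedding within $\delta$ of $h|_Y$, then $g$ extends to a PL embedding of $X$ within $\epsilon$ of $h|_X$. If $g$ ranges over a finite set, the extensions can be taken from a finite set independent of $h$.
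\end{lemma}

\begin{proof}
If the first claim fails, there are counterexamples $(h_i,g_i)$ with $h_i\to h\in\cF$ and $g_i\to h|_Y$. Choose PL embeddings $p_i\to h$ by Theorem \ref{close}(a). By Theorem \ref{close}(b), for large $i$ there are PL homeomorphisms $\psi_i\to\id$ with $\psi_i\circ p_i=g_i$ on $Y$. The extensions $\psi_i\circ p_i|_X$ converge to $h|_X$, a contradiction.

For the second claim, take the $\delta$ that corresponds to $\epsilon/2$, and cover $\cF$ by finitely many sets of diameter less than $\epsilon/2$. For each $g$, and each of these sets that contains some $h$ within $\delta$ of $g$ on $Y$, choose one extension within $\epsilon/2$ of that $h$.
\end{proof}

In the next lemma, $\cW$ is either the grid of closed unit cubes of $\R^n$ or a dyadic Whitney decomposition of $\R^n\setminus I^n$. In both cases, cubes that meet have side lengths within a factor $4$ of each other. The second case is needed only in Section \ref{secloc}. For $Q=c_Q+[0,\ell_Q]^n\in\cW$, let $Q^*$ be the union of the cubes of $\cW$ that meet $Q$. It contains the $\ell_Q/4$-neighborhood of $Q$. Given $f:\R^n\to\R^N$, let $z_Q\in\Z^N$ satisfy $\ell_Q^{-1}f(c_Q)-z_Q\in[0,1)^N$. We normalize $f$, and any other map $u$, at $Q$ by
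\[
u^Q(x)=\ell_Q^{-1}u(c_Q+\ell_Qx)-z_Q.
\]

\begin{lemma}\label{approx}
Let $\cF$ be a compact set of embeddings $[-5,5]^n\to\R^N$ and let $\delta>0$. Suppose that the restriction of $f^Q$ to $[-5,5]^n$ belongs to $\cF$ for all $Q\in\cW$. Then there is a PL map $g:\bigcup\cW\to\R^N$ such that, for every $Q\in\cW$:
\begin{enumerate}[(a)]
\item $|g-f|\le\delta\ell_Q$ on $Q$;
\item $g|_{Q^*}$ is an embedding, and its normalization at $Q$ belongs to a finite set that depends only on $\cF$ and $\delta$.
\end{enumerate}
In particular, the maps $g|_{Q^*}$ are uniformly bi-Lipschitz.
\end{lemma}

\begin{proof}
Color the cubes with $m=m(n)$ colors so that cubes that meet have different colors. Two disjoint cubes of $\cW$ in $Q^*$ are at distance at least $\ell_Q/4$. By compactness, their images under $f$ are at distance at least $c_1\ell_Q$, where $c_1=c_1(\cF)>0$. Choose $\delta_m<\min(\delta,c_1/8)$. Then choose $\delta_{m-1}>\dots>\delta_1$ in turn, so that Lemma \ref{extend} applies with error $4\delta_{i-1}$ on $Y$ and error $\delta_i$ on $X$. Only finitely many pairs $(X,Y)$ will occur after normalization.

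We define $g$ on the cubes of color $i$ by induction on $i$. We keep three properties: $|g-f|\le\delta_i\ell_Q$ on each treated cube $Q$; the map $g$ is injective on the union of any two treated cubes that meet; and the normalized restrictions to treated cubes belong to a finite set.

Let $Q$ have color $i$, and let $Y$ be the union of the cubes of smaller color that meet $Q$. The map $g$ embeds $Y$, by induction for cubes that meet and by the choice of $\delta_m$ for cubes that do not. Its normalization at $Q$ belongs to a finite set. Indeed, for a neighbor $Q'$ the vector $(\ell_{Q'}/\ell_Q)z_{Q'}-z_Q$ is bounded and lies in $\frac14\Z^N$. Lemma \ref{extend} now extends $g$ to $X=Y\cup Q$ with the three properties. After the last color, the same argument applied to $Q^*$ gives (b).
\end{proof}

Apply this to the unit grid and to all $L$-bi-Lipschitz maps $f:\R^n\to\R^N$, with a fixed $\delta<1/(4L)$. Two points at distance at most $1$ lie in a common $Q^*$, and for other pairs we can use $\|g-f\|\le\delta$. So the resulting maps $g$ are uniformly bi-Lipschitz PL embeddings, and they form a family of finite type.

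The next lemma says that a good PL approximation has product neighborhoods of definite thickness, however complicated it is on small scales. Put $\cB=[-2,2]^n\times I^d$.

\begin{lemma}\label{chart}
For each $\eta\in(0,1]$ there is $\kappa=\kappa(\eta,n,d,L)\in(0,\eta]$ with the following property. Let $f:\R^n\to\R^N$ be $L$-bi-Lipschitz, let $g$ be a PL embedding with $\|g-f\|\le\kappa$, and let $M=g(\R^n)$. For every $x_0\in\R^n$ there is a PL embedding $\Theta:\cB\to\R^N$ such that:
\begin{enumerate}[(a)]
\item $\Theta(x,0)=g(x_0+x)$, and $\Theta(x,z)\notin M$ for $z\neq0$;
\item $|\Theta(x,z)-g(x_0+x)|\le\eta$ on $\cB$;
\item every point within $\kappa$ of $g(x_0+I^n)$ lies in the interior of $\Theta(\cB)$;
\item $\dist(\Theta(x,z),M)\geq\kappa$ if $|z|_\infty\geq1/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $(f_i,g_i)$ is a counterexample for $\kappa=1/i$. We may assume that $x_0=0$, $f_i(0)=0$, and $f_i\to f$ locally uniformly. Let $H$ be given by Lemma \ref{flat} for $f$ on $D=[-3,3]^n$. Rescaling the variable $z$, we arrange that
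\[
|H(x,z)-f(x)|<\tfrac12\min(\eta,1/L)\qquad\text{on }\cB.
\]
Let $H_i\to H$ be PL homeomorphisms. Both $H_i|_D$ and $g_i|_D$ converge to $f|_D$. So Theorem \ref{close}(b) gives, for large $i$, PL homeomorphisms $\Theta_i\to H$ of $\R^N$ with $\Theta_i=g_i$ on $D$.

For large $i$, (b) holds and $\Theta_i(\cB)$ is at distance at least $1/(3L)$ from $g_i(\R^n\setminus D)$. Since $\Theta_i$ is injective, (a) follows. The compact sets $H(\cB\cap\{|z|_\infty\geq1/2\})$ and $f(D)$ are disjoint, which gives (d) for large $i$. So are $H(\partial\cB)$ and $f(I^n)$. Hence a closed ball of radius $1/i$ centered on $g_i(I^n)$ misses $\Theta_i(\partial\cB)$ for large $i$, which gives (c). This is a contradiction.
\end{proof}

We call $\Theta$ an \emph{$\eta$-chart at $x_0$}. Conditions (a)--(d) involve $g$ only on a cube of fixed size about $x_0$, because the rest of $M$ is far away. So we can make finite choices of charts when $g$ ranges over a family of finite type.

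We now move one approximation onto another. It is important that the constants $\delta_0$ and $C_0$ below do not depend on the families.

\begin{lemma}\label{move}
There are $\delta_0\in(0,1/(4L))$ and $C_0\geq1$, depending only on $n$, $d$ and $L$, with the following property. Let $f:\R^n\to\R^N$ be $L$-bi-Lipschitz, and let $g,g'$ be PL embeddings within $\delta_0$ of $f$. Then there is a PL homeomorphism $\sigma$ of $\R^N$ such that
\[
\sigma\circ g=g',\qquad\|\sigma-\id\|\le C_0,\qquad\sigma(y)=y\ \text{ if }\dist(y,f(\R^n))\geq C_0.
\]
If $g$ and $g'$ range over families of finite type, then $\sigma$ can be taken from a family of finite type.
\end{lemma}

\begin{proof}
Choose an integer $r$ with $r\kappa(1)\geq2\sqrt nL+2$. Apply Lemma \ref{chart} with $\eta=1$ after shrinking source and target by the factor $r$. For any PL embedding $u$ within $1$ of $f$, and any unit cube $Q$ with center $x_0$, we obtain a chart for $u$ over $x_0+[-2r,2r]^n$. Its image lies in a ball $B_R(f(x_0))$, with $R=R(n,d,L)$. Its interior contains $u'(3Q)$ for every map $u'$ within $1$ of $f$.

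Color the unit cubes by their positions modulo $p\Z^n$, where $p>2LR+5$ is an integer. There are $m=p^n$ colors. For cubes of one color, the cubes $5Q$ are disjoint, and so are the balls $B_R(f(x_0))$. Choose $1/(4L)>\delta_m>\dots>\delta_0$ in turn, so that Lemma \ref{extend} applies with error $\delta_{i-1}$ on $Y$ and error $\delta_i$ on $X$, whenever $X=5Q$ and $Y$ is a union of unit cubes in $X$.

We construct PL embeddings $g^0=g,g^1,\dots,g^m$ such that $\|g^i-f\|\le\delta_i$ and $g^i=g'$ on all cubes of color at most $i$. Suppose $g^{i-1}$ is given and $Q$ has color $i$. Let $Z$ be the union of the cubes of smaller color in $5Q$, and let $A=5Q\setminus\operatorname{int}3Q$. Consider the map equal to $g'$ on $Q\cup Z$ and to $g^{i-1}$ on $Z\cup A$. It is well defined. It is injective, since $\dist(Q,A)=1$ and $\delta_{i-1}<1/(4L)$. Extend it to $5Q$ by Lemma \ref{extend}, and by $g^{i-1}$ outside $5Q$. The result $g_Q$ is within $\delta_i$ of $f$ and equals $g^{i-1}$ outside $3Q$. It is an embedding, because $\dist(3Q,\R^n\setminus5Q)=1$.

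Read $g_Q$ in the chart for $g^{i-1}$ at $Q$. It becomes a PL embedding of the base cube into the box, equal to the inclusion near the boundary and mapping the interior into the interior. Theorem \ref{zeeman} gives a PL homeomorphism $\sigma_Q$ of $\R^N$, supported in the chart, with $\sigma_Q\circ g^{i-1}=g_Q$. Here we use that the rest of $g^{i-1}(\R^n)$ misses the chart, by Lemma \ref{chart}(a).

The maps $\sigma_Q$ of color $i$ have disjoint supports. Let $\sigma^i$ be their product, and put $g^i=\sigma^i\circ g^{i-1}$. This map equals $g_Q$ on each $3Q$ of color $i$ and $g^{i-1}$ elsewhere, so it has the required properties. Finally $g^m=g'$, and we take $\sigma=\sigma^m\circ\dots\circ\sigma^1$ and $C_0=2Rm$.

For the last statement, use the finite sets of Lemma \ref{extend} for the maps $g_Q$, and make finite choices of the charts and the maps $\sigma_Q$. Only boundedly many supports meet a unit cube. Hence, by induction, the $\sigma^i$ and the $g^i$ have finite type.
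\end{proof}

The map $\sigma$ may pull points very close to the surface. The following lemma will compensate for this.

\begin{lemma}\label{repel}
There is $\kappa_*=\kappa_*(n,d,L)\in(0,1)$ with the following property. Let $g$ range over a family of finite type of PL embeddings, each within $\kappa_*$ of an $L$-bi-Lipschitz map $\R^n\to\R^N$, and write $M=g(\R^n)$. For every $A\geq1$ there are PL homeomorphisms $E=E_g$ of $\R^N$, forming a family of finite type, such that $\|E-\id\|\le1$, $E(y)=y$ if $y\in M$ or $\dist(y,M)\geq1$, and
\begin{equation}\label{eqrepel}
\dist(E(y),M)\geq\min\{A\dist(y,M),\kappa_*\}\qquad\text{for }y\in\R^N.
\end{equation}
\end{lemma}

\begin{proof}
Put $m=5^n$ and $\eta_1=(100mL)^{-1}$. Define $\kappa_i=\kappa(\eta_i)$, $\eta_{i+1}=\kappa_i/2$, and $\kappa_*=\eta_{m+1}$. Then
\begin{equation}\label{coarse}
|x-x'|\le L\big(|g(x)-g(x')|+2\eta_1\big).
\end{equation}
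Color the points of $\Z^n$ by their classes modulo $5\Z^n$. At each point of color $i$ take an $\eta_i$-chart, making finite choices. Charts of one color have disjoint images, by \eqref{coarse} and Lemma \ref{chart}(b). As the charts are PL and there are finitely many up to translation, Lemma \ref{chart}(a) gives $a\in(0,1)$ such that
\begin{equation}\label{compare}
a^{1/2}|z|_\infty\le\dist(\Theta(x,z),M)\le a^{-1/2}|z|_\infty
\end{equation}
for all of them. Put $A'=a^{-m}A$.

We first build a model map of $\cB$. Triangulate $\cB$ so that $|z|_\infty$ is affine on simplices and takes only the values $0$ and $1$ at vertices, $I^n\times I^d$ is a subcomplex, and $x$ varies by at most $\eta_1/L$ on each simplex. For this, take a fine triangulation of $[-2,2]^n$ and the cone triangulation of $I^d$, and subdivide their product without new vertices. Now form two derived subdivisions. A simplex in $I^n\times I^d$ on which $|z|_\infty$ is not constant is starred at height $|z|_\infty=1/(2A')$ in the first, and at height $1/2$ in the second. All other simplices are starred at their barycenters in both.

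Let $e(x,z)=(x',z')$ be the simplicial isomorphism from the first subdivision to the second. It is the identity on $\partial\cB$ and on $\{z=0\}$, and it satisfies
\begin{equation}\label{model}
|x'-x|\le\eta_1/L,\qquad|z'|_\infty\geq|z|_\infty,\qquad|z'|_\infty\geq\min\{A'|z|_\infty,\tfrac12\}\ \text{ if }x\in I^n.
\end{equation}
To check the last inequality, consider a derived simplex in $I^n\times I^d$. If it has no vertex of height $1$, then $e$ multiplies heights on it by $A'$. If it has such a vertex, it has none of height $0$, and its image has height at least $1/2$.

Let $E_i$ be $\Theta\circ e\circ\Theta^{-1}$ on each chart of color $i$, and the identity elsewhere. It moves points by at most $5\eta_1$, and it fixes $M$ and all points at distance more than $\eta_i$ from $M$. Put $E=E_m\circ\dots\circ E_1$. Only \eqref{eqrepel} remains to be proved.

Let $y_0=y$, $y_i=E_i(y_{i-1})$ and $d_i=\dist(y_i,M)$. If $d_i>\eta_{i+1}$ for some $i\geq0$, no later map moves $y_i$, and $d_m\geq\kappa_*$. So assume $d_i\le\eta_{i+1}$ for all $i$. By \eqref{compare} and \eqref{model}, we always have $d_i\geq ad_{i-1}$.

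Choose $x$ with $|y-g(x)|\le\eta_1$, and $x_0\in\Z^n$ with $|x-x_0|_\infty\le1/2$. Let $i$ be the color of $x_0$. Since $|y_{i-1}-g(x)|\le6m\eta_1$, inequality \eqref{coarse} shows that
\begin{equation}\label{near}
|y_{i-1}-g(x')|\le\eta_1\quad\Longrightarrow\quad x'\in x_0+I^n.
\end{equation}
If $y_{i-1}$ were in no chart of color $i$, then \eqref{near} and Lemma \ref{chart}(c) would give $d_i=d_{i-1}>\kappa_i>\eta_{i+1}$, which we have excluded. So it lies in such a chart. By \eqref{near} and Lemma \ref{chart}(b), this is the chart at $x_0$, and $y_{i-1}\in\Theta(I^n\times I^d)$. Since $d_i<\kappa_i$, Lemma \ref{chart}(d) shows that $y_i$ has height less than $1/2$ in this chart. Then \eqref{model} and \eqref{compare} give $d_i\geq aA'd_{i-1}$. Therefore $d_m\geq a^mA'd_0=Ad_0$.
\end{proof}

For every $L$-bi-Lipschitz $f:\R^n\to\R^N$, we now fix a PL embedding $g[f]$ given by Lemma \ref{approx} for the unit grid and $\delta=\delta_0$. These embeddings form one family of finite type. Given an integer $\Lambda\geq2$, put
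\[
f_k(x)=\Lambda^kf(\Lambda^{-k}x),\qquad g_k=g[f_k],\qquad M_k=g_k(\R^n),\qquad k\in\Z.
\]

\begin{theorem}\label{steps}
For every $A\geq1$ there are an integer $\Lambda\geq2$ and a constant $C_2\geq2$, depending only on $n,d,L$ and $A$, and PL homeomorphisms $T_k$ of $\R^N$, such that:
\begin{enumerate}[(a)]
\item $T_k(g_k(x))=g_{k+1}(\Lambda x)$;
\item $|T_k(y)-\Lambda y|\le C_2$, and $T_k(y)=\Lambda y$ if $\dist(y,M_k)\geq C_2$;
\item $\dist(T_k(y),M_{k+1})\geq A\dist(y,M_k)$ for all $y\in\R^N$;
\item the maps $T_k$ and $T_k^{-1}$, over all $f$ and $k$, form a family of finite type.
\end{enumerate}
\end{theorem}

\begin{proof}
Choose integers $r\geq4C_0/\kappa_*$ and $\Lambda\geq4A/\kappa_*$. The embeddings $g_k'(x)=\Lambda^{-1}g_{k+1}(\Lambda x)$ have finite type and are within $\delta_0$ of $f_k$. Lemma \ref{move} gives maps $\sigma_k$ of finite type with $\sigma_k\circ g_k=g_k'$. They are $B$-bi-Lipschitz for some $B$ independent of $f$ and $k$.

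Apply Lemma \ref{repel} to the maps $r^{-1}g_k(r\,\cdot)$, with constant $B$, and scale back. We obtain maps $E_k$ of finite type that fix $M_k$, move points by at most $r$, are the identity outside the $r$-neighborhood of $M_k$, and satisfy
\[
\dist(E_k(y),M_k)\geq\min\{B\dist(y,M_k),\kappa_*r\}.
\]
Put $T_k=\Lambda\,\sigma_k\circ E_k$. Then (a), (b) and (d) hold.

For (c), let $u=\dist(y,M_k)$ and $v=\dist(E_k(y),M_k)$. Since $M_{k+1}=\Lambda\sigma_k(M_k)$,
\[
\dist(T_k(y),M_{k+1})\geq\Lambda\max\{v/B,\ v-2C_0\}.
\]
If $v<\kappa_*r$, then $v\geq Bu$, and the right side is at least $\Lambda u$. Otherwise $v\geq4C_0$ and $u\le v+r\le2v/\kappa_*$, so the right side is at least $\Lambda v/2\geq\Lambda\kappa_*u/4$. In both cases it is at least $Au$.
\end{proof}

\section{A bi-Lipschitz extension of $f$}\label{secMT}

We begin with two lemmas that do not involve $f$. Let $\Hy=\{(x,h):x\in\R^n,\ h>0\}$, with the hyperbolic metric $h^{-2}(|dx|^2+dh^2)$. Let $\cJ$, $\cM$, $\cX$ and $\cN$ be as in Section \ref{Pre}. We assume the following for some constant $C_3$.

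\begin{itemize}
\item[($*$)] Each vertex of $\cJ$ lies in at most $C_3$ simplices. There is a homeomorphism $b:\cM\to\Hy$ that is $C_3$-bi-Lipschitz on each simplex, where simplices carry the metric of the regular unit simplex.
\end{itemize}

\begin{lemma}\label{primitive}
Assume $(*)$. Let $j\geq2$, and let $S$ be a finite subset of an abelian group $\Gamma$. There is a finite set $S'\subset\Gamma$, depending only on $S$, $n$ and $C_3$, such that every $j$-cocycle $o$ on $\cX$ with values in $S$ is the coboundary of a cochain with values in $S'$.
\end{lemma}

\begin{proof}
We may replace $\Gamma$ by the subgroup generated by $S$, and then by one of its cyclic summands. If $\Gamma$ is finite, the claim follows because $\cX$ is contractible. So let $\Gamma=\Z$. Identify $\cM$ with $\Hy$ by $b$. In this proof, bounds depend only on $S$, $n$ and $C_3$.

We first find a bounded real primitive. Let $\cX'$ be the restriction of $\cJ'$ to $\cM$. It subdivides $\cX$, with boundedly many simplices in each cell. By the acyclic carrier theorem, there is a chain map $\gamma:C_*(\cX')\to C_*(\cX)$ that is a left inverse to subdivision and sends each simplex into the smallest closed cell containing it. There are finitely many combinatorial types of cells, so we can take $\gamma$ with bounded coefficients. Then $o'=o\circ\gamma$ is a bounded simplicial cocycle.

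The open vertex stars of $\cX'$ have bounded multiplicity and a uniform Lebesgue number. Take a smooth partition of unity $\{\phi_v\}$ subordinate to them, with bounded hyperbolic gradients. The Whitney form
\[
\omega=\sum_{(v_0,\dots,v_j)}o'(v_0,\dots,v_j)\,\phi_{v_0}\,d\phi_{v_1}\wedge\dots\wedge d\phi_{v_j},
\]
where the sum is over ordered simplices, is smooth, closed and bounded. Its integral over each simplex is the value of $o'$. Hence $\int_e\omega=o(e)$ for each $j$-cell $e$ of $\cX$.

For $\lambda\geq1$ let $F_\lambda(x,h)=(x,\lambda h)$. This map preserves vertical hyperbolic lengths and divides horizontal ones by $\lambda$. For a $(j-1)$-cell $e$, let $V(e)$ be the $j$-chain swept out by $F_\lambda(e)$, $1\le\lambda<\infty$. Its volume is at most a constant times
\[
\int_1^\infty\lambda^{-(j-1)}\,\frac{d\lambda}\lambda<\infty.
\]
So $a(e)=\int_{V(e)}\omega$ is a bounded cochain. For a $j$-cell $e$, the volume of $F_\lambda(e)$ is $O(\lambda^{-(j-1)})$, which tends to $0$. Stokes' theorem on the chain swept out by $e$ therefore gives $o=\partial^*a$, for the appropriate orientation of the chains $V$.

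It remains to pass to integers. Since $\cX$ is contractible and $j\geq2$, there are an integer cochain $a'$ with $\partial^*a'=o$ and a real $(j-2)$-cochain $u$ with $a-a'=\partial^*u$. The cochain
\[
a'+\partial^*\lfloor u\rfloor=a-\partial^*(u-\lfloor u\rfloor)
\]
is integer valued and bounded, and its coboundary is $o$.
\end{proof}

Order the vertices of $\cJ'$, and orient the cells of $\cX$. Under $(*)$ each block has boundedly many vertices, so the order identifies it with a subcomplex of one fixed simplex. The \emph{model} of a cell $e$ is this subcomplex, together with the subcomplexes corresponding to the faces of $e$ and their blocks, and with the orientations. There are finitely many models.

\begin{lemma}\label{frame}
Assume $(*)$. There is a trivialization $\tau:\cM\times I^d\to\cN$ whose restrictions over the cells, read in their models, belong to a finite list depending only on $n$, $d$ and $C_3$.
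\end{lemma}

\begin{proof}
We construct such trivializations over successive skeleta. Over the vertices, choose one for each model. Over the edges, choose one extension for each model and each boundary trivialization, using (O1).

Let $j\geq2$, and suppose $\tau$ has been constructed over the $(j-1)$-skeleton with a finite list. Its restrictions over the boundaries of $j$-cells then also belong to a finite list. By (O2), $o(\tau)$ takes values in a fixed finite set. Lemma \ref{primitive} gives a cochain $a$ with values in a fixed finite set such that $\partial^*a=-o(\tau)$. For each model of a $(j-1)$-cell and each possible value of $a$, choose one representative as in (O3), and modify $\tau$ by these. The new trivialization again has a finite list, and its obstruction vanishes. Extend it over the $j$-cells, choosing one extension for each model and each boundary trivialization. The process ends at $j=n+1$.
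\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $W=\R^N\setminus f(\R^n)$. We will identify $W$ with $\partial\cN$ for a suitable pair $(\cJ,\cM)$, and then apply Lemma \ref{frame}.

\smallskip
\emph{Step 1: Distance functions.}
Choose a periodic triangulation $\cK_0$ of $\R^N$ in which the image of every $g[f]$ is a full subcomplex. For such an image $M$, let $\rho_M$ be affine on the simplices of $\cK_0$ and equal to $\dist(\cdot,M)$ at the vertices. These functions are uniformly Lipschitz, and
\[
C_1^{-1}\dist(y,M)\le\rho_M(y)\le C_1\dist(y,M)
\]
with $C_1=C_1(n,d,L)$. The upper bound follows from the Lipschitz bound. The lower bound holds on each simplex, because simplices have bounded diameter and vertices outside $M$ are at distance at least $c$ from $M$.

Apply Theorem \ref{steps} with $A=8C_1^2$. This fixes $\Lambda$ and the maps $T_k$. Writing $\rho_k=\rho_{M_k}$, we have
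\begin{equation}\label{grow}
\rho_{k+1}\circ T_k\geq8\rho_k.
\end{equation}

\smallskip
\emph{Step 2: A manifold that contains all the scales.}
For each $k\in\Z$ take a slab $\R^N\times[0,3]$, with points denoted $(y,t)_k$. Glue $(y,3)_k$ to $(T_k(y),0)_{k+1}$. The result is a PL manifold homeomorphic to $\R^{N+1}$. By Theorem \ref{steps}(a), the sets $M_k\times[0,3]$ fit together into a submanifold $\cM$ of co-dimension $d$, and
\[
b\big((g_k(x),t)_k\big)=\big(\Lambda^{-k}x,\ \Lambda^{-k-t/3}\big)
\]
defines a homeomorphism $b:\cM\to\Hy$.

Choose a periodic subdivision $\cK$ of $\cK_0$ on whose simplices all the maps $T_k^{-1}$ are affine. The simplices of the triangulations $T_k^{-1}\cK$ fall into finitely many classes modulo $\Z^N$. So there is a periodic triangulation $\cK'$ that subdivides $\cK$ and all the $T_k^{-1}\cK$. In the $k$th slab, put the following triangulations and functions on the levels $t=0,1,2,3$:
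\[
\begin{array}{c|cccc}
t&0&1&2&3\\\hline
\text{triangulation}&\cK&\cK'&\cK'&T_k^{-1}\cK\\
\text{function }u_t&\rho_k&2\rho_k&\frac12\rho_{k+1}\circ T_k&\rho_{k+1}\circ T_k
\end{array}
\]
These data agree under the gluing. The functions $u_i$ are uniformly Lipschitz and comparable to $\dist(y,M_k)$, and $u_{i+1}\geq2u_i$ by \eqref{grow}.

Divide the slab into the prisms $\Delta\times[0,1]$ with $\Delta\in\cK$, $\Delta\times[1,2]$ with $\Delta\in\cK'$, and $\Delta\times[2,3]$ with $\Delta\in T_k^{-1}\cK$. Their ends are already triangulated. In order of increasing dimension, triangulate each prism as the cone on its boundary from its center. This gives a triangulation $\cJ$ of the glued manifold. Its simplices, in the coordinates of their slabs, fall into finitely many classes modulo $\Z^N$, independently of $f$ and $k$.

On a prism $\Delta\times[i,i+1]$, both $u_i$ and $u_{i+1}$ are affine in $y$. They are nonnegative and vanish exactly on $\cM$. So $\cM$ is a full subcomplex. Since the $g_k$ are uniformly bi-Lipschitz, $(*)$ holds with $C_3=C_3(n,d,L)$. Let $\tau$ be given by Lemma \ref{frame}. It maps $\cM\times\partial I^d$ homeomorphically onto $\partial\cN$.

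\smallskip
\emph{Step 3: A level set.}
Define a continuous function $\rho$ on the glued manifold by
\[
\rho\big((y,t)_k\big)=(i+1-t)\,u_i(y)+(t-i)\,u_{i+1}(y),\qquad i\le t\le i+1.
\]
The $y$-coordinates of the vertices of $\cJ$ fall into finitely many classes modulo $\Z^N$, and $M_k$ is a subcomplex of $\cK_0$. Hence $u_i\geq c$ at every vertex outside $\cM$, and $\rho\geq c$ on every simplex disjoint from $\cM$.

On a mixed simplex $\alpha*\beta$, the functions $u_i,u_{i+1}$ are affine and vanish on $\alpha$. Therefore
\[
\rho\big((1-s)p+sq\big)=s\,w(p,q,s),\qquad p\in\alpha,\quad q\in\beta,\quad0\le s\le1,
\]
where $c\le w\le C$ and $w$ is $C$-Lipschitz. For $s$ below a fixed constant, $\partial_s(sw)\geq c/2$. Fix $\epsilon=\epsilon(n,d,L)>0$ small. Every solution of $sw=\epsilon$ lies in $[\epsilon/C,\epsilon/c]$. So there is exactly one solution $s=s(p,q)$, and it is uniformly Lipschitz in $(p,q)$.

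Put $\Sigma=\{\rho=\epsilon\}$. The formula
\[
\psi\Big(\frac{p+q}2\Big)=\big(1-s(p,q)\big)p+s(p,q)\,q
\]
is consistent on common faces. It defines a homeomorphism $\psi:\partial\cN\to\Sigma$ that preserves each simplex of $\cJ$ and is uniformly bi-Lipschitz on its part in each simplex.

\smallskip
\emph{Step 4: The level set is a copy of $W$.}
An \emph{orbit} is a sequence $(y_k)_{k\in\Z}$ with $y_{k+1}=T_k(y_k)$ and $y_k\notin M_k$. The segments $\{y_k\}\times[0,3]$ of an orbit form a line, and these lines partition the complement of $\cM$. Along each line $\rho$ increases strictly from $0$ to $\infty$, so the line meets $\Sigma$ exactly once.

By Theorem \ref{steps}(b) and (c), the sequence $\Lambda^{-k}y_k$ is eventually constant, and its final value lies in $W$. Conversely, if $\xi\in W$, then $\dist(\Lambda^k\xi,M_k)\to\infty$. So there is exactly one orbit with $y_k=\Lambda^k\xi$ for large $k$. Sending each point of $\Sigma$ to the final value of its orbit thus defines a bijection $\pi:\Sigma\to W$.

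If $(y,t)_k\in\Sigma$, then $\dist(y,M_k)\geq c$. So there is $m_0=m_0(n,d,L)$ such that the orbit is at distance at least $C_2$ from the surfaces from step $k+m_0$ on. Hence
\begin{equation}\label{pi}
\pi\big((y,t)_k\big)=\Lambda^{-k-m_0}\,T_{k+m_0-1}\circ\dots\circ T_k(y).
\end{equation}
In particular $\pi$ is continuous, and Theorem \ref{steps}(b) gives
\begin{equation}\label{piclose}
\big|\pi\big((y,t)_k\big)-\Lambda^{-k}y\big|\le C\Lambda^{-k}.
\end{equation}
On the part of $\Sigma$ where $i\le t\le i+1$, we have
\[
t=i+\frac{\epsilon-u_i(y)}{u_{i+1}(y)-u_i(y)},\qquad u_{i+1}(y)-u_i(y)\geq\frac{u_{i+1}(y)}2\geq\frac\epsilon2.
\]
So $t$ is a uniformly Lipschitz function of $y$ there. By \eqref{pi} and Theorem \ref{steps}(d), $\Lambda^k\pi$ is uniformly bi-Lipschitz on the part of $\Sigma$ in any simplex of the $k$th slab.

\smallskip
\emph{Step 5: The extension.}
For $z\neq0$ put $p=b^{-1}(x,|z|_\infty)\in\cM$ and $\theta=z/|z|_\infty\in\partial I^d$. Define
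\[
G(x,z)=\pi\big(\psi(\tau(p,\theta))\big),\qquad G(x,0)=f(x).
\]
Then $G$ is a continuous bijection from $\R^N\setminus\R^n$ onto $W$, and a bijection of $\R^N$.

Suppose $p$ lies in the $k$th slab, so that $|z|_\infty$ is comparable to $\Lambda^{-k}$. The points $p$ and $\tau(p,\theta)$ lie in one block. So $p$ and $\psi(\tau(p,\theta))$ lie in simplices of $\cJ$ that share a vertex, in the same slab or in adjacent ones. The quantity $\Lambda^{-k}y$ varies by at most $C\Lambda^{-k}$ on a simplex of the $k$th slab. By Theorem \ref{steps}(b), it jumps by at most $C\Lambda^{-k}$ between slabs. At $p$ it equals $\Lambda^{-k}g_k(\Lambda^kx)$, which is within $\Lambda^{-k}$ of $f(x)$. With \eqref{piclose} we get
\[
|G(x,z)-f(x)|\le C|z|.
\]
Thus $G$ is continuous on $\R^N$. By invariance of domain it is a homeomorphism.

Cover $\R^N\setminus\R^n$ by the compact pieces on which $p$ lies in a given simplex of $\cJ'$, and $\tau(p,\theta)$ lies in a given simplex of $\cJ'$. This cover is locally finite. On such a piece, with $p$ in the $k$th slab, the map $(x,z)\mapsto(p,\theta)$ multiplies distances by a factor comparable to $\Lambda^k$. The map $\tau$ is uniformly bi-Lipschitz, because it comes from a finite list of PL homeomorphisms and the simplices of $\cJ'$ have finitely many shapes. The map $\psi$ is uniformly bi-Lipschitz by Step 3. The map $\pi$ multiplies distances by a factor comparable to $\Lambda^{-k}$, by Step 4. So $G$ is $K$-bi-Lipschitz on each piece, with $K=K(n,d,L)$.

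A continuous map on a segment is $K$-Lipschitz if the segment is covered by finitely many closed sets on each of which the map is $K$-Lipschitz. Hence $G$ is $K$-Lipschitz on every segment that misses $\R^n$, and $G^{-1}$ is $K$-Lipschitz on every segment that misses $f(\R^n)$. Since $n+1<N$, almost every translate of a given segment misses both of these sets. By continuity, $G$ and $G^{-1}$ are $K$-Lipschitz on $\R^N$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Part (i) is immediate from Theorem \ref{main}.

For (ii), identify the spheres with $\R^n\cup\{\infty\}$ and $\R^N\cup\{\infty\}$, and rotate the target so that $f(\infty)=\infty$. Write $\langle x\rangle=(1+|x|^2)^{1/2}$. The chordal distance from $x$ to $x'$ is $2|x-x'|/(\langle x\rangle\langle x'\rangle)$, and that from $x$ to $\infty$ is $2/\langle x\rangle$. It follows that $L^{-1}\le\langle f(x)\rangle/\langle x\rangle\le L$, and that $f|_{\R^n}$ is $L^3$-bi-Lipschitz in the Euclidean metric. Its extension $G$ has $|G(0)|\le L$, so $\langle G(y)\rangle$ is comparable to $\langle y\rangle$. The same formulas show that $G$ is bi-Lipschitz in the chordal metric.

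For (iii), necessity is clear. David and Semmes \cite[Proposition 17.4]{DS} proved that a bi-Lipschitz map from a compact subset of $\R^n$ into $\R^N$ extends to a bi-Lipschitz embedding of $\R^n$ when $N\geq2n+1$. Apply this to the inverse of the given embedding of $M$, and then apply Theorem \ref{main}.
\end{proof}

\section{Lipschitz submanifolds of co-dimension at least three are locally flat}\label{secloc}

To prove Theorem \ref{local}, we complete a piece of the submanifold to a bi-Lipschitz copy of $\R^n$. In this section constants may depend on the map $f$.

\begin{lemma}\label{complete}
Let $f:[-3,3]^n\to\R^N$ be bi-Lipschitz. Then $f|_{I^n}$ extends to a bi-Lipschitz embedding of $\R^n$ into $\R^N$.
\end{lemma}

\begin{proof}
Let $H$ be given by Lemma \ref{flat}, and put $h=H|_{\R^n}$. Let $\cW$ be a Whitney decomposition of $\R^n\setminus I^n$. Consider the normalized maps $h^Q$ on $[-5,5]^n$. For small $Q$ they are uniformly bi-Lipschitz. As $\ell_Q\to\infty$ they subconverge to isometric embeddings, because $H$ is at bounded distance from an isometry. Only finitely many cubes have size in a given compact subinterval of $(0,\infty)$. So the closure of this family is a compact set of embeddings, and Lemma \ref{approx} applies to $h$.

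Let $\ell(x)$ be the side of a cube of $\cW$ containing $x$, with $\ell(x)=0$ on $I^n$. Call $x,x'$ \emph{separated} if $|x-x'|\geq\frac14\max\{\ell(x),\ell(x')\}$. There is $L'$ such that
\begin{equation}\label{sep}
|x-x'|/L'\le|h(x)-h(x')|\le L'|x-x'|\qquad\text{for separated }x,x'.
\end{equation}
This is clear if both points lie in $[-3,3]^n$, or if $|x-x'|$ is large. The remaining separated pairs lie in a compact set and stay a definite distance apart. For them \eqref{sep} follows from the continuity and injectivity of $h$.

Let $g$ be given by Lemma \ref{approx} with $\delta=1/(16L')$. Put $\tilde f=f$ on $I^n$ and $\tilde f=g$ elsewhere. Then $|\tilde f-h|\le\delta\ell$. So $\tilde f$ satisfies \eqref{sep} with $2L'$ in place of $L'$. Two points that are not separated lie in a common $Q^*$, where $g$ is uniformly bi-Lipschitz. Hence $\tilde f$ is bi-Lipschitz.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
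Choose a bi-Lipschitz map $f:[-3,3]^n\to M$ such that $f(0)=p$ and $f(I^n)$ is a neighborhood of $p$ in $M$. By Lemma \ref{complete} and Theorem \ref{main}, $f|_{I^n}$ extends to a bi-Lipschitz homeomorphism $G$ of $\R^N$. For a small ball $B$ centered at $p$, both $M\cap B$ and $G(\R^n)\cap B$ equal $f(I^n)\cap B$.
\end{proof}

\section{The co-dimension in Theorem \ref{main} is optimal}\label{secopt}

The examples in this section are classical. They show that in the excluded dimensions there need not even be a topological extension.

\begin{proof}[Proof of Proposition \ref{sharp}]
The extension exists for $d\geq3$ by Theorem \ref{main}, and for $n=d=1$ by \cite{Tu}.

Let $d=2$. Take a PL embedding $\gamma:\R\to\R^3$ that is standard outside a compact set and is knotted as a trefoil. Then $\gamma\times\id_{\R^{n-1}}$ is a bi-Lipschitz embedding of $\R^n$ into $\R^{n+2}$. The fundamental group of the complement of its image is the trefoil group, which is not abelian. That of $\R^{n+2}\setminus\R^n$ is $\Z$.

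Let $d=1$ and $n\geq2$. Gehring observed, and Martin \cite[Theorem 3.7]{Ma} proved, that a Fox--Artin construction gives a bi-Lipschitz ball in $\R^3$ with wild boundary sphere. By Bing's theorem \cite{Bi1} that a $1$-LCC sphere in $\R^3$ is tame, this sphere fails to be $1$-LCC at some point. Send a different point of the sphere to infinity, as in the proof of Corollary \ref{cor}(ii). We obtain a bi-Lipschitz embedding $f:\R^2\to\R^3$ whose image is not $1$-LCC. The image of $f\times\id_{\R^{n-2}}$ is not $1$-LCC either, since contractions of loops can be projected to $\R^3$. But the image of $\R^n$ under a homeomorphism of $\R^{n+1}$ is always $1$-LCC.
\end{proof}

\end{document}
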